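\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{a4wide}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{coro}{Corollary}
\theoremstyle{definition}
\newtheorem{Def}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}

\title{The exact semiclassical spectral gap\\ for almost every partially expanding map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $E$ be a smooth expanding map of the circle, and let $\hat F_\nu$ be the
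transfer operator, at frequency $\nu$ in the neutral direction, of the circle
extension of $E$ with roof function $\tau$. Faure proved that under a generic
condition the spectral radius of $\hat F_\nu$ is at most
$(\min E')^{-1/2}+o(1)$. We prove that for almost every $C^\infty$ roof
function, in the sense of prevalence, the spectral radius converges as
$|\nu|\to\infty$, and that its limit is $\exp(\frac12\Pr(-2\log E'))$, where
$\Pr$ is the topological pressure. This is the value conjectured by Faure and
Weich. The result comes with a rate of convergence, and it holds with any smooth
real potential and for open maps. The proof controls sums over orbits with
random phases at times much longer than the Ehrenfest time.\footnote{Mathematics
Subject Classification: 37D30, 37C30, 37D35, 81Q20, 60G15.
Keywords: transfer operator, Ruelle resonances, topological pressure, diagonal
approximation, prevalence.}
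\end{abstract}

\tableofcontents

\section{Introduction}

Under an expanding map, a smooth density relaxes to equilibrium at rates given
by a discrete set of eigenvalues of the transfer operator, the Ruelle
resonances. When the dynamics also has a neutral direction, each frequency $\nu$
in that direction carries its own resonances. The long time behavior of
correlations then depends on where these resonances lie as $|\nu|\to\infty$. The
simplest system in which this question arises is the extension of an expanding
circle map $E$ by rotations of a second circle, through an angle $\tau(x)$ called
the roof function.

For such systems Dolgopyat \cite{Do} showed, under a non-integrability condition,
that the spectral radius at high frequency stays away from $1$. Explicit bounds
were found by Tsujii \cite{Ts08} for suspension semiflows, and by Faure
\cite[Theorem 2]{Fa} for circle extensions. Faure's theorem says that the
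spectral radius is at most $(\min E')^{-1/2}+o(1)$ if the map is ``partially
captive''. Nakano, Tsujii and Wittsten \cite{NTW} proved that this hypothesis is
generic. Arnoldi, Faure and Weich \cite{AFW} extended the bound to open maps with
a potential $V$, and Tsujii \cite{Ts18} improved his estimate for generic
semiflows with very non-uniform expansion.

Write $J=\log E'$. Faure and Weich \cite{FW} conjectured that, generically, the
upper limit of the logarithm of the spectral radius is
\begin{equation}\label{eq:conj}
\tfrac12\Pr\big(2(V-J)\big).
\end{equation}
This parallels the conjecture of Jakobson and Naud \cite{JN} for hyperbolic
surfaces. For open maps, under captivity and pinching assumptions, Faure and Weich
proved an upper bound which exceeds \eqref{eq:conj} by a quarter of an average of
$J$. In the other direction, Naud \cite{Na} studied circle extensions of certain
analytic Anosov maps. He found resonances of modulus at least
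$\exp(\frac52\Pr(-2J)-\varepsilon)$ for infinitely many $\nu$. With positive
probability for a random roof function, he also found one of modulus at least
$\exp(\frac12\Pr(-2J)-\varepsilon)$ for some $\nu\ne0$. Recently Moy \cite{Mo}
obtained the gap $\frac12\Pr(-2J)$ in a different limit, that of random covers of
large degree of an Anosov surface, at bounded frequency.

\paragraph{Random phases beyond the Ehrenfest time:}
The value \eqref{eq:conj} comes from the diagonal approximation, in which
different orbits of length $n$ are treated as if their phases were independent.
Passing from orbit sums to eigenvalues costs a power of $\nu$, so a sharp result
requires $n/\log\nu\to\infty$. The approximation was justified in \cite{FW} up to
twice the local Ehrenfest time. For Gaussian roof functions, Gossart \cite{Go}
proved a central limit theorem for the traces when $n\le c\log\nu$.

In this paper we show that \eqref{eq:conj} is the true limit for almost every
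smooth $\tau$. This is Theorem \ref{th:main}. As in \cite{Go}, we add a smooth
Gaussian field to the roof function and split off an independent component with a
short correlation length $\delta$. We then work at times $n$ much larger than
$\log\nu$, at which the phases are very far from independent.

The idea is the following. Two orbits can have correlated phases only if they
visit the same places up to the precision $\delta$, in some order. A position
known up to $\delta$ determines the next $m\approx\log(1/\delta)$ symbols of the
orbit. Hence each orbit is correlated with roughly $n^{n/m}$ others at most, and
this number is subexponential in $n$. This gives the upper bound, Theorem
\ref{th:upper}. The lower bound, Theorem \ref{th:lower}, needs more, because we
must exclude that the trace is accidentally small at even one large real $\nu$. We
do this by showing that the gradient of the trace with respect to the random
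field has an almost deterministic length.

Several tools are borrowed. Bounding a spectral radius by high moments of a power
is classical for random matrices \cite{Ge}. The use of traces to produce
resonances follows \cite{Na}, and the splitting of a transfer operator into a
triangular part and a trace class part follows Baladi and Tsujii \cite{BT}.
Controlling a gradient through the operator norm of the Hessian is the idea of
Chatterjee's second order Poincar\'e inequalities \cite{Ch}. The integration by
parts in Section \ref{ss:small} is a standard device of Malliavin calculus.

\section{Model and results}

\subsection{The partially expanding map}

Let $S^1=\R/\Z$, with its distance $d$. Let $E:S^1\to S^1$ be a $C^\infty$ map of
degree $k\ge2$ such that
\[
E_{\min}:=\min E'>1 .
\]
We put $\Lambda:=\max E'\ge2$ and $J:=\log E'$, and we choose the origin so that
$E(0)=0$. For $\tau\in C^\infty(S^1;\R)$, the map studied in \cite{Fa} is
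\[
f(x,\vartheta)=\Big(E(x),\ \vartheta+\frac{\tau(x)}{2\pi}\Big),
\qquad (x,\vartheta)\in\mathbb{T}^2 .
\]
Birkhoff sums are written $h_l:=\sum_{i=0}^{l-1}h\circ E^i$. The pressure $\Pr(h)$
is the supremum of $\mathrm{Ent}(\mu)+\int h\,d\mu$ over the $E$-invariant
probability measures $\mu$, where $\mathrm{Ent}$ is the entropy.

\subsection{The reduced transfer operator}

Fix a potential $V\in C^\infty(S^1;\R)$ and put $A:=e^V$. For $\nu\in\R$ let
\begin{equation}\label{eq:F}
\hat F_\nu\varphi:=A\,e^{\ii\nu\tau}\,\varphi\circ E .
\end{equation}
For $V=0$ and $\nu\in\Z$, this is the action of $\Psi\mapsto\Psi\circ f$ on the
functions $\varphi(x)e^{2\pi\ii\nu\vartheta}$. The transpose $L_\nu$ of
$\hat F_\nu$ satisfies
\begin{equation}\label{eq:L}
L_\nu^lu(y)=\sum_{E^lx=y}G_l(x)e^{\ii\nu\tau_l(x)}u(x),
\qquad G_l(x):=\prod_{i=0}^{l-1}\frac{A}{E'}(E^ix).
\end{equation}
The number which governs the spectrum is
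\[
\boxed{\rho:=\exp\Big(\tfrac12\Pr\big(2(V-J)\big)\Big).}
\]
Throughout the paper, $s\ge1$ is any integer so large that
\begin{equation}\label{eq:s}
2\sqrt{k\Lambda}\,\|A\|_\infty E_{\min}^{-s}\le\rho/16 .
\end{equation}
We give the Sobolev space $H^s(S^1)$ the norm
$\|u\|_s=(\|u\|_{L^2}^2+\|u^{(s)}\|_{L^2}^2)^{1/2}$, and we give $H^{-s}(S^1)$ the
dual norm. We write $r(\hat F_\nu)$ for the spectral radius of $\hat F_\nu$ on
$H^{-s}$, which is that of $L_\nu$ on $H^s$. In $\{|z|>\rho/16\}$ the spectrum
consists of isolated eigenvalues of finite multiplicity (see Lemma \ref{lem:LY}).
These are the \textbf{Ruelle resonances} in that region.

\subsection{Almost every roof function}

\begin{Def}[\cite{HSY}]
A property holds for \textbf{almost every} $\tau\in C^\infty(S^1;\R)$ if it holds
on a prevalent set. This means a Borel set $\mathcal T$ for which there is a
compactly supported probability measure on $C^\infty(S^1;\R)$ giving full mass to
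every translate of $\mathcal T$.
\end{Def}

Prevalent sets are dense and are stable under countable intersections. In finite
dimension they are the Borel sets of full Lebesgue measure.

\begin{Def}
Let $1<\alpha<2$. An \textbf{$\alpha$-admissible field} is a random series
\[
X(x)=\sum_{p\ge0}\sigma_p\big(\xi_p\cos2\pi px+\xi'_p\sin2\pi px\big),
\]
where the $\xi_p,\xi_p'$ are independent standard Gaussian variables, $\sigma_p$
decays faster than every power of $p$, and for some $c>0$
\begin{equation}\label{eq:sigma}
\sigma_p\ge c\exp\big(-(\log(p+2))^\alpha\big)\qquad\text{for all }p\ge 0.
\end{equation}
\end{Def}

Such a field is almost surely $C^\infty$. It remains admissible when multiplied by
an arbitrarily small positive constant.

\subsection{Main results on the spectral radius of $\hat F_\nu$}

\begin{theo}\label{th:main}
\textbf{Semiclassical limit of the spectral radius.}
Fix $E$ and $V$. For almost every $\tau\in C^\infty(S^1;\R)$ and every $\beta<1$,
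\[
\boxed{r(\hat F_\nu)=\rho+O\big((\log|\nu|)^{-\beta}\big)
\qquad\text{as }|\nu|\to\infty,\ \nu\in\R .}
\]
\end{theo}

This follows from the next two theorems. In both of them,
$\tau_0\in C^\infty(S^1;\R)$ is arbitrary, $X$ is an $\alpha$-admissible field,
$\tau=\tau_0+X$, and $0<\beta<\frac2\alpha-1$. The constants $C$ and $\nu_0$
depend on $\tau$.

\begin{theo}\label{th:upper}
\textbf{Spectral gap.}
Almost surely, $r(\hat F_\nu)\le\rho+C(\log|\nu|)^{-\beta}$ for all real $\nu$
with $|\nu|$ large. Moreover, for every $R>\rho$ there is $\nu_0$ such that
\begin{equation}\label{eq:powers}
\|\hat F_\nu^{\,l}\|_{H^{-s}\to H^{-s}}\le C|\nu|^{2s+2}R^l
\qquad\text{for all }l\ge0,\ |\nu|\ge\nu_0 .
\end{equation}
\end{theo}

\begin{theo}\label{th:lower}
\textbf{Existence of resonances at the edge of the gap.}
Almost surely, for all real $\nu$ with $|\nu|$ large, $\hat F_\nu$ has a resonance
of modulus at least $\rho-C(\log|\nu|)^{-\beta}$.
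\end{theo}

\paragraph{Remarks:}
\begin{itemize}
\item For $V=0$, the case of \cite{Fa}, we check in Appendix \ref{app:gibbs} that
\begin{equation}\label{eq:compare}
k^{-1/2}\le\rho\le E_{\min}^{-1/2}.
\end{equation}
The second inequality is strict unless $E(x)=kx$. So for almost every $\tau$,
Theorem \ref{th:main} strictly improves the bound of \cite[Theorem 2]{Fa} for every
nonlinear $E$. For linear $E$ it shows that this bound is attained.
\item A remark after Theorem 2 in the arXiv version of \cite{Fa} proposes the bound
$k^{-1/2}+o(1)$ for almost all $\tau$. The first inequality in \eqref{eq:compare}
is an equality exactly when $J$ is cohomologous to a constant. So the proposed
bound is true in that case and false in all others.
\item Appendix \ref{app:open} proves the same limit for the open maps of \cite{FW}.
\item Some roof functions must be excluded: for $V=0$ and $\tau=0$ one has
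$r(\hat F_\nu)=1$. Our method is probabilistic. It does not decide whether partial
captivity alone implies the conclusion, and it does not apply to a prescribed
function such as $\cos2\pi x$.
\end{itemize}

\subsection{Consequence for correlation functions}

\begin{coro}
Let $V=0$. For almost every $\tau$ the following holds.
\begin{enumerate}
\item If $R>\rho$, the operators $\hat F_\nu$, $\nu\in\Z$, have altogether finitely
many resonances $\lambda_1,\dots,\lambda_q$ of modulus at least $R$. For
$\Psi_1,\Psi_2\in C^\infty(\mathbb T^2)$ there are polynomials $P_i$ such that
\[
\int_{\mathbb T^2}(\Psi_1\circ f^l)\,\Psi_2=\sum_{i=1}^qP_i(l)\lambda_i^l+O(R^l)
\qquad\text{as }l\to\infty .
\]
\item If $R<\rho$, all but finitely many of these operators have a resonance of
modulus larger than $R$.
\end{enumerate}
\end{coro}

\begin{proof}
The statements on resonances follow from Theorem \ref{th:main}. Write
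$\Psi_1=\sum\varphi_\nu(x)e^{2\pi\ii\nu\vartheta}$ and
$\Psi_2=\sum u_\nu(x)e^{-2\pi\ii\nu\vartheta}$. The integral equals
$\sum_\nu\int u_\nu\,\hat F_\nu^{\,l}\varphi_\nu$, and the $H^s$ norms of $u_\nu$
and $\varphi_\nu$ decay rapidly in $\nu$. The bound \eqref{eq:powers} holds for
almost every $\tau$ (Section \ref{ss:end}), so the terms with $|\nu|\ge\nu_0$
contribute $O(R^l)$. In each of the remaining terms, use the Jordan decomposition
of the part of $\hat F_\nu$ with spectrum in $\{|z|\ge R\}$.
\end{proof}

\section{Proof of Theorem \ref{th:upper} on the spectral gap}\label{sec:upper}

Complex conjugation exchanges $L_\nu$ and $L_{-\nu}$, so we only consider
$\nu\ge0$. We put $e_p(x):=e^{2\pi\ii px}$. Constants $C,c>0$ may change from line
to line. They never depend on $\nu$ or on the time. From now on, those which may
depend on $\tau$ are written $C_\tau$.

\subsection{Reduction to finitely many Fourier modes}

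\begin{lem}\label{lem:LY}
For $u\in H^s$,
\begin{equation}\label{eq:LY}
\|L_\nu u\|_s\le\frac\rho{16}\|u\|_s+C_\tau(1+\nu)^s\|u\|_{L^2}.
\end{equation}
\end{lem}

\begin{proof}
Let $\mathcal Pu(y):=\sum_{Ex=y}u(x)$. Then
$\|\mathcal P\|_{L^2\to L^2}\le\sqrt{k\Lambda}$ and
$(\mathcal Pu)'=\mathcal P(u'/E')$. Since
$L_\nu u=\mathcal P(G_1e^{\ii\nu\tau}u)$, we get
\[
(L_\nu u)^{(s)}=\mathcal P\Big((E')^{-s}G_1e^{\ii\nu\tau}u^{(s)}
+\sum_{i<s}b_iu^{(i)}\Big),\qquad\|b_i\|_\infty\le C_\tau(1+\nu)^{s-i}.
\]
By \eqref{eq:s}, the first term contributes at most
$\frac\rho{32}\|u^{(s)}\|_{L^2}$ to the $L^2$ norm. For the others use
\[
(1+\nu)^{s-i}\|u^{(i)}\|_{L^2}\le\varepsilon\|u^{(s)}\|_{L^2}
+C_\varepsilon(1+\nu)^s\|u\|_{L^2}
\]
with $\varepsilon$ small. Finally $\|L_\nu u\|_{L^2}\le C\|u\|_{L^2}$.
\end{proof}

Applied to functions with only very high frequencies, \eqref{eq:LY} shows that the
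essential spectral radius is at most $\rho/16$. Let $\Pi$ be the projection on the
modes $e_p$ with $|p|\le\nu^2$, and let $B:=L_\nu(1-\Pi)$. Since
$\|(1-\Pi)u\|_{L^2}\le\nu^{-2s}\|u\|_s$, the operator norms on $H^s$ satisfy, for
large $\nu$,
\begin{equation}\label{eq:B}
\|B\|\le\rho/8,\qquad\|L_\nu\|\le C_\tau\nu^s .
\end{equation}

\begin{lem}\label{lem:modes}
Let $\nu$ be large and $n\ge1$. Suppose that
\begin{equation}\label{eq:modes}
\|L_\nu^le_p\|_{L^2}\le\nu\rho^l\qquad\text{for }0\le l\le n,\ |p|\le\nu^2 .
\end{equation}
Then $\|L_\nu^l\|\le C_\tau\nu^{2s+2}\rho^l$ for $0\le l\le n$.
\end{lem}

\begin{proof}
Iterating \eqref{eq:LY} gives, for $|p|\le\nu^2$,
\[
\|L_\nu^le_p\|_s\le\Big(\frac\rho{16}\Big)^l\|e_p\|_s
+C_\tau\nu^s\sum_{i<l}\Big(\frac\rho{16}\Big)^{l-1-i}\nu\rho^i
\le C_\tau\nu^{2s}\rho^l .
\]
Summing over $p$, we get $\|L_\nu^l\Pi\|\le C_\tau\nu^{2s+2}\rho^l$. Conclude with
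\eqref{eq:B} and the identity $L_\nu^l=B^l+\sum_{i=1}^lL_\nu^i\Pi B^{l-i}$.
\end{proof}

\subsection{Cylinders and weights}

The points of $E^{-l}(0)$ cut $[0,1)$ into $k^l$ half-open intervals $I_w$, indexed
by the itineraries $w\in\{0,\dots,k-1\}^l$. We call them \textbf{$l$-cylinders}.
Each has length at least $\Lambda^{-l}$ and is mapped bijectively onto $[0,1)$ by
$E^l$. Each contains at most one point of $\Fix(E^l)$.

For $x\in\Fix(E^n)$ define
\begin{equation}\label{eq:weights}
W_x:=\frac{G_n(x)}{1-1/(E^n)'(x)},\qquad
Z_n:=\Big(\sum_{x\in\Fix(E^n)}W_x^2\Big)^{1/2},\qquad a_x:=\frac{W_x}{Z_n}.
\end{equation}
The numbers $a_x^2$ define an $E$-invariant probability measure $\pi_n$ on
$\Fix(E^n)$. The next lemma is all that we need from the thermodynamic formalism.
It is proved in Appendix \ref{app:gibbs}.

\begin{lem}\label{lem:gibbs}
There are $C,c,\gamma>0$ with the following properties.
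\begin{enumerate}
\item[(a)] $\sum_{E^lx=y}G_l(x)^2\le C\rho^{2l}$ for all $l\ge1$ and $y\in S^1$.
\item[(b)] $Z_n\ge c\rho^n$ for large $n$.
\item[(c)] Let $n$ be large, $1\le m\le n/2$ and $\eta=(\Lambda+1)\Lambda^{-m}$. For
all $z\in S^1$ and $1\le l\le n/2$,
\[
\pi_n\{x:d(x,z)\le\eta\}\le Ce^{-\gamma m},\qquad
\pi_n\{x:d(x,E^lx)\le\eta\}\le Ce^{-\gamma m}.
\]
\end{enumerate}
\end{lem}

\subsection{A random field at small scale}

Since $(1+\beta)\alpha<2$, we can fix $b$ with
\[
\frac12<b<\frac1{(1+\beta)\alpha}.
\]
To a large integer $n$ we attach
\begin{equation}\label{eq:param}
m:=\lfloor n^b\rfloor,\qquad\delta:=\Lambda^{-m},\qquad
N:=\lceil\delta^{-2}\rceil,\qquad\cA:=(3n^2)^{\lceil n/m\rceil}.
\end{equation}
We have $\log\cA=O(n^{1-b}\log n)$ and $b>1/2$. Therefore
\begin{equation}\label{eq:loss}
n^C\cA=e^{o(m)}\qquad\text{for every fixed }C.
\end{equation}
Consider the normalized Fej\'er kernel
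\[
\Phi(t):=\Big(\frac{\sin\pi Nt}{N\sin\pi t}\Big)^2=\sum_{p=0}^{N-1}\kappa_p\cos2\pi pt,
\qquad\kappa_p\ge0,\quad\sum_p\kappa_p=1 .
\]
It satisfies $0\le\Phi\le\Phi(0)=1$, and $\Phi(t)\le(2N\delta)^{-2}\le\delta^2$
when $d(t,0)\ge\delta$. Let $g=(g_p,g_p')_{0\le p<N}$ be a standard Gaussian vector
in $\R^{2N}$, and put
\[
Y(x):=n^2\sum_{p=0}^{N-1}\sqrt{\kappa_p}\,\big(g_p\cos2\pi px+g'_p\sin2\pi px\big).
\]
Then $\EE[Y(x)Y(y)]=n^4\Phi(x-y)$.

The frequency and the time are tied as follows: for a large integer $j$,
\begin{equation}\label{eq:time}
\nu\in[j,j+1],\qquad n:=\lfloor(\log j)^{1+\beta}\rfloor .
\end{equation}
Then $m=o(\log j)$, so that $e^m=j^{o(1)}$.

\begin{lem}\label{lem:split}
For large $j$ and each $\nu\in[j,j+1]$, the function $\nu\tau$ has the same law as
$\psi+Y$, where $\psi$ is a random real function independent of $Y$.
\end{lem}

\begin{proof}
For $p<N$, \eqref{eq:sigma} gives
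$\log(1/\sigma_p)\le Cm^\alpha\le C(\log j)^{(1+\beta)b\alpha}=o(\log j)$. Hence
$\nu^2\sigma_p^2\ge n^4\ge n^4\kappa_p$. Take for $\psi$ the sum of $\nu\tau_0$ and
of an independent Gaussian series with variances $\nu^2\sigma_p^2-n^4\kappa_p$,
where $\kappa_p:=0$ for $p\ge N$.
\end{proof}

We will condition on $\psi$. So in Sections \ref{ss:moment} and
\ref{ss:hess}--\ref{ss:small} we put
\[
\Theta:=\psi+Y ,
\]
where $\psi$ is an arbitrary deterministic real function. All estimates there are
for large $n$ and are \emph{uniform in $\psi$}.

\subsection{Square root cancellation}\label{ss:moment}

Let $1\le l\le n$, and let $\Omega\subset S^1$ contain at most one point of each
$l$-cylinder. For $1\le q\le n$ and $\bx=(x_1,\dots,x_q)\in\Omega^q$ put
\[
\mu_\bx:=\sum_{i=1}^q\sum_{t=0}^{l-1}\mathrm{Dirac}_{E^tx_i},\qquad
O(\bx):=\operatorname{supp}\mu_\bx,\qquad\Theta(\bx):=\int\Theta\,d\mu_\bx .
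\]
The total mass of $\mu_\bx$ is at most $n^2$.

\begin{Def}
Two tuples $\bx,\by\in\Omega^q$ are \textbf{related}, written $\bx\sim\by$, if each
of the sets $O(\bx)$, $O(\by)$ lies in the closed $\delta$-neighborhood of the
other.
\end{Def}

\begin{lem}\label{lem:related}
\begin{enumerate}
\item[(a)] If $\bx\not\sim\by$, then
$|\EE e^{\ii(\Theta(\bx)-\Theta(\by))}|\le e^{-n^4/8}$.
\item[(b)] Each $\bx\in\Omega^q$ is related to at most $\cA^q$ tuples.
\end{enumerate}
\end{lem}

\begin{proof}
(a) By symmetry, assume that some $z\in O(\bx)$ is at distance more than $\delta$
from $O(\by)$. The centered Gaussian variable $\zeta:=\int Y\,d(\mu_\bx-\mu_\by)$
satisfies
\[
\EE[\zeta\,Y(z)]=n^4\int\Phi(t-z)\,d(\mu_\bx-\mu_\by)(t)\ge n^4(1-n^2\delta^2)\ge n^4/2 .
\]
Since $\EE Y(z)^2=n^4$, the Cauchy--Schwarz inequality gives
$\EE\zeta^2\ge n^4/4$. The modulus to be estimated equals
$\exp(-\frac12\EE\zeta^2)$.

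(b) Let $\by\sim\bx$. The point $y_i$ is determined by the first $l$ symbols of its
itinerary. It is therefore determined by the $m$-cylinders containing the points
$E^{tm}y_i$, $0\le t<l/m$. Each of these points is within $\delta$ of one of the at
most $n^2$ points of $O(\bx)$. A closed interval of length $2\delta$ meets at most
three $m$-cylinders. So there are at most $(3n^2)^{\lceil l/m\rceil}\le\cA$
possibilities for each $y_i$.
\end{proof}

\begin{prop}\label{prop:moment}
For any family $(c_x)_{x\in\Omega}$ of vectors in a complex Hilbert space,
\[
\EE\Big\|\sum_{x\in\Omega}c_xe^{\ii\Theta_l(x)}\Big\|^{2n}
\le\Big(2\cA\sum_{x\in\Omega}\|c_x\|^2\Big)^n .
\]
\end{prop}

\begin{proof}
We may assume $\sum\|c_x\|^2=1$. Put $c_\bx:=\prod_i\|c_{x_i}\|$. The left side is
at most
\[
\sum_{\bx,\by\in\Omega^n}c_\bx c_\by\,\big|\EE e^{\ii(\Theta(\bx)-\Theta(\by))}\big| .
\]
By $c_\bx c_\by\le\frac12(c_\bx^2+c_\by^2)$ and Lemma \ref{lem:related}(b), the
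related pairs contribute at most $\cA^n$. Since $\#\Omega\le k^n$, we have
$(\sum\|c_x\|)^{2n}\le k^{n^2}$. So the other pairs contribute at most
$k^{n^2}e^{-n^4/8}\le1$.
\end{proof}

\subsection{End of the proof}\label{ss:endupper}

Let $\nu,n,j$ be as in \eqref{eq:time}, and let $1\le l\le n$ and $p\in\Z$. Apply
Proposition \ref{prop:moment} to \eqref{eq:L}, with $\Omega=E^{-l}(y)$ and
$c_x=G_l(x)e_p(x)$. By Jensen's inequality and Lemmas \ref{lem:split} and
\ref{lem:gibbs}(a),
\[
\EE\|L_\nu^le_p\|_{L^2}^{2n}\le\int_{S^1}\EE|L_\nu^le_p(y)|^{2n}dy\le(C\cA\rho^{2l})^n .
\]
Since $\cA=j^{o(1)}$, Markov's inequality gives
\[
\PP\big(\|L_\nu^le_p\|_{L^2}>\tfrac j2\rho^l\big)\le(4C\cA j^{-2})^n\le j^{-n}.
\]
Choose a $j^{-n/2}$-dense set $\mathcal G_j\subset[j,j+1]$ with at most $3j^{n/2}$
points. The series $\sum_jn\,j^2j^{-n/2}$ converges. By the Borel--Cantelli lemma,
almost surely, for all large $j$,
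\begin{equation}\label{eq:grid1}
\|L_\nu^le_p\|_{L^2}\le\tfrac j2\rho^l
\qquad\text{for }\nu\in\mathcal G_j,\ 1\le l\le n,\ |p|\le(j+1)^2 .
\end{equation}
By Lemma \ref{lem:gibbs}(a) and the Cauchy--Schwarz inequality,
$|\partial_\nu L_\nu^le_p|\le C_\tau nk^{n/2}\rho^l$. Also
$nk^{n/2}j^{-n/2}\to0$. So \eqref{eq:grid1} implies \eqref{eq:modes} for all
$\nu\in[j,j+1]$ when $j$ is large. Lemma \ref{lem:modes} then gives
\[
r(\hat F_\nu)\le\|L_\nu^n\|^{1/n}\le\rho\,(C_\tau\nu^{2s+2})^{1/n}
\le\rho+C_\tau(\log\nu)^{-\beta}.
\]
In particular, if $R>\rho$ then $\|L_\nu^n\|\le R^n$ for large $\nu$. Write any
$l\ge 0$ as $qn+l'$ with $0\le l'<n$, and apply Lemma \ref{lem:modes} to
$L_\nu^{l'}$. This gives \eqref{eq:powers} and proves Theorem \ref{th:upper}.
\qed

\section{Proof of Theorem \ref{th:lower} on the existence of resonances}\label{sec:lower}

\subsection{From traces to resonances}

The flat trace of $L_\nu^n$ is
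\[
\Tr_n(\nu):=\sum_{x\in\Fix(E^n)}W_x\,e^{\ii\nu\tau_n(x)} .
\]

\begin{lem}\label{lem:trace}
For every smooth $\tau$, all large $\nu$ and all $n\ge1$,
\[
|\Tr_n(\nu)|\le C_\tau\,n\,\nu^{s+2}\max\big(r(\hat F_\nu),\rho/2\big)^n .
\]
\end{lem}

\begin{proof}
Write $L=L_\nu$. The coefficient of $e_p$ in $Le_{p'}$ is
\[
L_{p,p'}=\int_{S^1}A(x)e^{\ii\nu\tau(x)}e^{2\pi\ii(p'x-pE(x))}dx .
\]
Suppose that $|p|\ge|p'|>\nu^2$. Then $|p'-pE'|\ge(E_{\min}-1)|p|$, and $q$
integrations by parts give
$|L_{p,p'}|\le C_{\tau,q}(\nu/|p|)^q\le C_{\tau,q}|p|^{-q/2}$. Let $S'$ be the
operator whose matrix consists of these entries, with zeros elsewhere. Its trace
norm on $H^s$ is at most $C_{\tau,q}\sum_{|p|>\nu^2}|p|^{1+s-q/2}$. For a large fixed
$q$, this tends to $0$ as $\nu\to\infty$.

Put $T:=B-S'$ and $S:=L\Pi+S'$. By \eqref{eq:B}, for large $\nu$,
\[
L=T+S,\qquad\|T\|\le\rho/4,\qquad\|S\|_{\mathrm{tr}}\le C_\tau\nu^{s+2}.
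\]
Moreover $T_{p,p'}=0$ unless $|p|<|p'|$, so the diagonal entries of $T^n$ vanish.
The operator $L^n-T^n$ is of trace class, and
\begin{equation}\label{eq:flat}
\tr(L^n-T^n)=\sum_{p\in\Z}\int_{S^1}G_n\,(E^n)'\,e^{\ii\nu\tau_n}
e^{-2\pi\ii p(E^nx-x)}dx=\Tr_n(\nu).
\end{equation}
To see the last equality, note that $x\mapsto E^nx-x$ is a smooth covering of the
circle. The integrals are the Fourier coefficients of the push-forward of the
density $G_n(E^n)'e^{\ii\nu\tau_n}$ by this covering. Their sum is the value of the
push-forward at $0$, which is $\Tr_n(\nu)$.

We now use the standard properties of Fredholm determinants \cite[Chapter 3]{Si}.
For $|z|\le2/\rho$ put
\[
M(z):=(1-zT)^{-1}(1-zL)=1-z(1-zT)^{-1}S,\qquad D(z):=\det M(z).
\]
The function $D$ is holomorphic, and
$\log|D(z)|\le\|M(z)-1\|_{\mathrm{tr}}\le C_\tau\nu^{s+2}$. It vanishes at $z$ only
if $1/z$ is in the spectrum of $L$. The operator $M'M^{-1}$ is conjugate, by $1-zT$,
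to $T(1-zT)^{-1}-L(1-zL)^{-1}$. Since $D'/D=\tr(M'M^{-1})$, \eqref{eq:flat} gives,
near $z=0$,
\[
\log D(z)=-\sum_{n\ge1}\frac{z^n}n\Tr_n(\nu).
\]
Let $r:=\max(r(\hat F_\nu),\rho/2)$. Then $\log D$ is holomorphic in $|z|<1/r$,
vanishes at $0$, and has real part at most $C_\tau\nu^{s+2}$. By Carath\'eodory's
inequality, its $n$-th Taylor coefficient has modulus at most
$2C_\tau\nu^{s+2}r^n$.
\end{proof}

It remains to show that the trace is not small. From now on $l=n$ and
$\Omega=\Fix(E^n)$ in the notation of Section \ref{ss:moment}, so $O(x)$ is the
periodic orbit of $x$. We regard the normalized trace as a function of the Gaussian
vector $g$:
\[
U(g):=\sum_{x\in\Omega}a_xe^{\ii\Theta_n(x)} .
\]

\begin{prop}\label{prop:small}
For large $n$, uniformly in $\psi$ and in $t\ge e^{-n}$,
\[
\PP(|U|\le t)\le e^m\,t^{3/2}.
\]
\end{prop}

An exponent larger than $1$ is what will allow us to treat all real $\nu$. The
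proof occupies the next three subsections.

\subsection{The Hessian of the trace}\label{ss:hess}

Write $Y_n(x)=g\cdot v_x$ with $v_x\in\R^{2N}$. The dot always denotes the bilinear
product. We have $v_x\cdot v_y=n^4\sum_{0\le i,i'<n}\Phi(E^ix-E^{i'}y)$, and
therefore
\begin{equation}\label{eq:v}
0\le v_x\cdot v_y\le n^6,\qquad|v_x|^2\ge n^5,\qquad
v_x\cdot v_y\le n^6\delta^2\ \text{ if }d(O(x),O(y))>\delta .
\end{equation}
Here the distance between two sets is the smallest distance between their points.
The gradient and the Hessian of $U$ are
\[
\nabla U=\ii\sum_xa_xe^{\ii\Theta_n(x)}v_x,\qquad
\HH=-\sum_xa_xe^{\ii\Theta_n(x)}v_xv_x^{T}.
\]
Proposition \ref{prop:moment} gives
\begin{equation}\label{eq:crude}
\EE|\nabla U|^{2n}\le(2\cA n^6)^n,\qquad
\EE\|\HH\|_{\mathrm{HS}}^{2n}\le(2\cA n^{12})^n ,
\end{equation}
where HS denotes the Hilbert--Schmidt norm. The operator norm of $\HH$ is much
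smaller.

\begin{lem}\label{lem:hess}
There is $c>0$ such that $(\EE\|\HH\|_{\mathrm{op}}^{2n})^{1/2n}\le e^{-cm}$.
\end{lem}

\begin{proof}
Put $a_\bx:=\prod_ia_{x_i}$ and $x_{n+1}:=x_1$. Then
\begin{equation}\label{eq:cycle}
\|\HH\|_{\mathrm{op}}^{2n}\le\tr(\HH\HH^*)^n
=\sum_{\bx,\by\in\Omega^n}a_\bx a_\by\,e^{\ii(\Theta(\bx)-\Theta(\by))}\,\Gamma(\bx,\by),
\end{equation}
where
\[
\Gamma(\bx,\by):=\prod_{i=1}^n(v_{x_i}\cdot v_{y_i})(v_{y_i}\cdot v_{x_{i+1}})\in[0,n^{12n}].
\]
The unrelated pairs contribute at most $n^{12n}k^{n^2}e^{-n^4/8}\le e^{-n^3}$ to the
expectation.

Put $\eta:=(\Lambda+1)\delta$. To $\bx$ we attach the graph on $\{1,\dots,n\}$ in
which $i\ne i'$ are joined when $d(O(x_i),O(x_{i'}))\le\eta$. Let $\omega(\bx)$ be
its number of connected components. We claim that
\begin{equation}\label{eq:Gamma}
\Gamma(\bx,\by)\le n^{12n}\delta^{2(\omega(\bx)-1)}\qquad\text{if }\bx\sim\by .
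\end{equation}
Fix $i$. For $z\in O(y_i)$, the set
$\mathcal J(z):=\{i':d(z,O(x_{i'}))\le\delta\}$ is not empty. If
$i'\in\mathcal J(z)$, then $d(Ez,O(x_{i'}))\le\Lambda\delta$. So $i'$ is equal or
joined to every element of $\mathcal J(Ez)$. Following the orbit of $y_i$, we see
that all the $i'$ with $d(O(y_i),O(x_{i'}))\le\delta$ lie in a single component.
Now there are at least $\omega(\bx)-1$ indices $i<n$ such that $i$ and $i+1$ lie in
different components. For each of them, \eqref{eq:v} shows that one of
$v_{x_i}\cdot v_{y_i}$ and $v_{y_i}\cdot v_{x_{i+1}}$ is at most $n^6\delta^2$. This
proves \eqref{eq:Gamma}. Grouping the factors around the $x_i$ instead gives the
same bound with $\omega(\by)$.

By $a_\bx a_\by\le\frac12(a_\bx^2+a_\by^2)$ and Lemma \ref{lem:related}(b), the
contribution of the related pairs to \eqref{eq:cycle} is therefore at most
\[
n^{12n}\cA^n\delta^{-2}\sum_{\bx\in\Omega^n}a_\bx^2\,\delta^{2\omega(\bx)} .
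\]
To estimate this sum, note that Lemma \ref{lem:gibbs}(c) and the invariance of
$\pi_n$ give, for each $x'\in\Omega$,
\[
\pi_n\{x:d(O(x),O(x'))\le\eta\}\le\theta:=Cn^2e^{-\gamma m}.
\]
If $\omega(\bx)=q$, the graph of $\bx$ contains a rooted spanning forest with $q$
roots. There are at most $\binom nqn^{n-q}$ such forests on $\{1,\dots,n\}$, since
a forest is specified by its roots and by the parents of the other vertices. For a
given forest, the sum of $a_\bx^2$ over the $\bx$ whose graph contains it is at most
$\theta^{n-q}$, as one sees by summing over the leaves first. Hence
\[
\sum_\bx a_\bx^2\,\delta^{2\omega(\bx)}
\le\sum_q\binom nq\delta^{2q}(n\theta)^{n-q}\le(\delta^2+n\theta)^n .
\]
Altogether,
\[
\EE\|\HH\|_{\mathrm{op}}^{2n}\le\delta^{-2}\big(n^{12}\cA\,(\delta^2+n\theta)\big)^n+e^{-n^3}.
\]
The lemma follows from \eqref{eq:loss}, since $\delta^{-2/n}\to1$.
\end{proof}

\subsection{The gradient of the trace}

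Put $Q:=|\nabla U|^2$ and $\widetilde Q:=\nabla U\cdot\nabla U$. We always have
$|\widetilde Q|\le Q\le n^6k^n$.

\begin{lem}\label{lem:grad}
There is $c>0$ such that the event
$\mathcal E:=\{Q\ge\frac12,\ |\widetilde Q|\le\frac1{12}\}$ has probability at least
$1-e^{-cmn}$.
\end{lem}

\begin{proof}
We first estimate the means. By \eqref{eq:v}, $|v_x+v_y|^2\ge2n^5$. Hence
$|\EE e^{\ii(\Theta_n(x)+\Theta_n(y))}|\le e^{-n^5}$, and
$|\EE\widetilde Q|\le n^6k^ne^{-n^5}\to0$.

Call $x\in\Omega$ \emph{separated} if $d(E^ix,E^{i'}x)>\eta$ for all
$0\le i<i'<n$, where again $\eta=(\Lambda+1)\delta$. This property depends only on
the orbit of $x$. If $x$ is not separated, its orbit contains a point $x'$ with
$d(x',E^lx')\le\eta$ for some $1\le l\le n/2$. So by Lemma \ref{lem:gibbs}(c), the
separated points have $\pi_n$-measure at least $1-Cn^2e^{-\gamma m}\ge\frac12$.

We claim that if $x$ is separated and $y\sim x$, then $y\in O(x)$. Choose
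$x'\in O(x)$ with $d(y,x')\le\delta$. Then $d(Ey,Ex')\le\Lambda\delta$. The point
$Ey$ is also within $\delta$ of some point of $O(x)$. That point is within $\eta$ of
$Ex'$, so it equals $Ex'$. By induction, $d(E^iy,E^ix')\le\delta$ for all $i\ge0$.
Since $E$ expands small distances, $y=x'$.

Write $\nabla U=u+u'$, where $u$ is the sum over the separated points. Then
$Q\ge|u|^2+2\operatorname{Re}(u\cdot\overline{u'})$. Expand the right side as a sum
over pairs $(x,y)$ with $x$ separated. By the claim, the related pairs occur only
in $|u|^2$, and each of them contributes $a_x^2|v_x|^2\ge0$. Keeping only those with
$y=x$, and using Lemma \ref{lem:related}(a) for the unrelated pairs, we get
\[
\EE Q\ge\tfrac12n^5-2n^6k^ne^{-n^4/8}\ge1 .
\]

We now use the Maurey--Pisier inequality \cite[Theorem 2.2]{Pi}. For a smooth real
function $h$ of a standard Gaussian vector, with bounded gradient, and for $q\ge2$,
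it gives
\[
\|h-\EE h\|_{L^q(\PP)}\le\tfrac\pi2\sqrt q\,\big\||\nabla h|\big\|_{L^q(\PP)} .
\]
Let $h$ be $Q$, $\operatorname{Re}\widetilde Q$ or $\operatorname{Im}\widetilde Q$.
In each case $|\nabla h|\le2\|\HH\|_{\mathrm{op}}|\nabla U|$. Take $q=n$. By
H\"older's inequality, Lemma \ref{lem:hess}, \eqref{eq:crude} and \eqref{eq:loss},
\[
\|h-\EE h\|_{L^n(\PP)}\le\pi\sqrt n\,e^{-cm}(2\cA n^6)^{1/2}\le e^{-cm/2}.
\]
So $\PP(|h-\EE h|>\frac1{48})\le(48e^{-cm/2})^n$. Together with the estimates of the
means, this proves the lemma with a smaller $c$.
\end{proof}

\subsection{Small values of the trace}\label{ss:small}

\begin{proof}[Proof of Proposition \ref{prop:small}]
For $z\in\mathbb C$ put $h(z):=(|z|^2+t^2)^{-3/4}$ and $\Xi(z):=z\,h(z)$. A direct
computation shows that $\partial_z\Xi$ is real and that
\[
\partial_z\Xi\ge\tfrac14h,\qquad|\partial_{\bar z}\Xi|\le\tfrac34h,\qquad|\Xi|\le h^{1/3}.
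\]
Let $\mathcal N:=-\Delta+g\cdot\nabla$ be the Ornstein--Uhlenbeck operator on
$\R^{2N}$. The function $U$ is bounded together with each of its derivatives.
Gaussian integration by parts gives
\begin{equation}\label{eq:ibp}
\EE\big[\Xi(U)\,\mathcal N\overline U\big]
=\EE\big[\nabla(\Xi(U))\cdot\nabla\overline U\big]
=\EE\Big[\partial_z\Xi(U)\,Q+\partial_{\bar z}\Xi(U)\,\overline{\widetilde Q}\Big].
\end{equation}
On $\mathcal E$, the real part of the last integrand is at least
$(\frac18-\frac1{16})h(U)=\frac1{16}h(U)$. Outside $\mathcal E$, both this integrand
and $h(U)$ are at most $e^{Cn}$ in modulus, because $t\ge e^{-n}$. By Lemma
\ref{lem:grad}, their integrals over the complement of $\mathcal E$ tend to $0$.

Put $I:=\EE h(U)$, which is finite. From \eqref{eq:ibp} and H\"older's inequality,
\[
I\le1+16\,\EE\big[h(U)^{1/3}|\mathcal NU|\big]
\le1+16\,I^{1/3}\big(\EE|\mathcal NU|^2\big)^{1/2}.
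\]
The commutation relation $\nabla\mathcal N=(\mathcal N+1)\nabla$ gives
$\EE|\mathcal NU|^2=\EE|\nabla U|^2+\EE\|\HH\|_{\mathrm{HS}}^2$. By
\eqref{eq:crude} and \eqref{eq:loss}, this is at most $e^{o(m)}$. Hence
$I\le e^{o(m)}$. Finally $h(U)\ge(2t^2)^{-3/4}$ when $|U|\le t$, so
$\PP(|U|\le t)\le2^{3/4}t^{3/2}I\le e^mt^{3/2}$.
\end{proof}

\subsection{End of the proofs of Theorems \ref{th:lower} and \ref{th:main}}\label{ss:end}

\begin{proof}[Proof of Theorem \ref{th:lower}]
Let $\nu,n,j$ be as in \eqref{eq:time}, and put $U_\nu:=\Tr_n(\nu)/Z_n$. For large
$j$ we have $j^{-8}\ge e^{-n}$. Lemma \ref{lem:split} and Proposition
\ref{prop:small} give
\[
\PP(|U_\nu|\le j^{-8})\le e^mj^{-12}=j^{-12+o(1)}.
\]
The set $\mathcal G_j':=[j,j+1]\cap j^{-10}\Z$ has $j^{10}+1$ points. By the
Borel--Cantelli lemma, almost surely, for all large $j$,
\begin{equation}\label{eq:grid2}
|U_\nu|>j^{-8}\qquad\text{for }\nu\in\mathcal G_j' .
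\end{equation}

To fill the gaps of this grid we bound $\partial_\nu U_\nu$. We have
$\partial_\nu U_\nu=\ii\langle\mathcal M_\nu,\tau\rangle$, where
\[
\mathcal M_\nu:=\sum_{x\in\Fix(E^n)}a_xe^{\ii\nu\tau_n(x)}\mu_x\in H^{-1}(S^1),
\qquad\|\mu_x\|_{H^{-1}}\le Cn .
\]
Apply Proposition \ref{prop:moment} in the Hilbert space $H^{-1}$. With Lemma
\ref{lem:split} it gives
$\PP(\|\mathcal M_\nu\|_{H^{-1}}>j/2)\le(C\cA n^2j^{-2})^n\le j^{-n}$. Let
$\mathcal G_j$ be the fine grid of Section \ref{ss:endupper}. Almost surely, for all
large $j$,
\begin{equation}\label{eq:grid3}
\|\mathcal M_\nu\|_{H^{-1}}\le j/2\qquad\text{for }\nu\in\mathcal G_j .
\end{equation}
Since $\|\partial_\nu\mathcal M_\nu\|_{H^{-1}}\le C_\tau n^2k^{n/2}$, it follows that
$\|\mathcal M_\nu\|_{H^{-1}}\le j$ on all of $[j,j+1]$. So
$|\partial_\nu U_\nu|\le C_\tau j$ on this interval, and \eqref{eq:grid2} gives
\[
|U_\nu|\ge j^{-8}-C_\tau j^{-9}\ge\tfrac12j^{-8}\qquad\text{for all }\nu\in[j,j+1].
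\]
Lemmas \ref{lem:gibbs}(b) and \ref{lem:trace} now yield
\[
c\,j^{-8}\rho^n\le|\Tr_n(\nu)|\le C_\tau\,n\,j^{s+2}\max\big(r(\hat F_\nu),\rho/2\big)^n .
\]
Taking $n$-th roots, we find that the maximum is at least
$\rho-C_\tau(\log\nu)^{-\beta}$. For large $\nu$ this exceeds $\rho/2$, so the
maximum is $r(\hat F_\nu)$. Being larger than the essential spectral radius,
$r(\hat F_\nu)$ is the modulus of a resonance.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
For $0<\beta<1$, let $\mathcal T_\beta$ be the set of $\tau$ which satisfy
\eqref{eq:grid1}, \eqref{eq:grid2} and \eqref{eq:grid3} for all large $j$. This is a
Borel subset of $C^\infty(S^1;\R)$. We have shown that the conclusions of Theorems
\ref{th:upper} and \ref{th:lower} hold for every $\tau\in\mathcal T_\beta$. Let
$\mathcal T$ be the intersection of the $\mathcal T_\beta$ over rational $\beta$.

Take $\sigma_p=(p+3)^{-\log\log(p+3)}$. The corresponding field $X$ is
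$\alpha$-admissible for every $\alpha\in(1,2)$. Hence
$\PP(\tau_0+X\in\mathcal T)=1$ for every $\tau_0$. Since $C^\infty(S^1;\R)$ is a
Polish space, the law of $X$ gives positive mass to some compact set. Its normalized
restriction to that set gives full mass to every translate of $\mathcal T$. So
$\mathcal T$ is prevalent.
\end{proof}

\appendix

\section{Estimates on the weights}\label{app:gibbs}

We use the following facts from \cite[Chapter 1]{Bo}. On a mixing subshift of finite
type, a H\"older function $h$ has a unique equilibrium measure. This measure gives to
the cylinder of an admissible word $w$ of length $l$ a mass comparable to
$\exp(h_l(x)-l\Pr(h))$, uniformly in $w$ and in the point $x$ of the cylinder. Two
H\"older functions have the same equilibrium measure if and only if their difference
is cohomologous to a constant. These facts apply to $E$ through its coding by the
full shift on $k$ symbols.

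\begin{proof}[Proof of Lemma \ref{lem:gibbs}]
Let $\mathfrak p$ be the equilibrium measure of $2(V-J)$. Then
\begin{equation}\label{eq:gibbs}
C^{-1}\rho^{2l}\,\mathfrak p[w]\le G_l(x)^2\le C\rho^{2l}\,\mathfrak p[w]
\qquad\text{for }x\in I_w,\ |w|=l .
\end{equation}
Summing over $w$ gives (a).

By \eqref{eq:gibbs}, each of the $k\ge2$ extensions of a word by one symbol carries
at least a fixed proportion of the mass of that word. Each therefore carries at most
a fixed proportion smaller than $1$. So there is $\gamma>0$ such that, for all words
$w,w'$,
\begin{equation}\label{eq:decay}
\mathfrak p[ww']\le Ce^{-\gamma|w'|}\,\mathfrak p[w].
\end{equation}
Every $n$-cylinder except the last one contains a point of $\Fix(E^n)$, and $W_x$ is
comparable to $G_n(x)$. Hence $Z_n^2\ge c\rho^{2n}(1-Ce^{-\gamma n})$, which gives
(b). It follows that $\pi_n(I_w)\le C\mathfrak p[w]$ whenever $|w|\le n$.

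An interval of length $O(\eta)$ meets a bounded number of $m$-cylinders. With
\eqref{eq:decay}, this gives the first bound in (c).

For the second bound, fix a word $w$ of length $l$. Parametrize $x\in I_w$ by
$y=E^lx\in[0,1)$. The real number $y-x\in(-1,1)$ is an increasing function of $y$,
with derivative at least $1-1/E_{\min}$. The condition $d(x,y)\le\eta$ means that
$y-x$ is within $\eta$ of $-1$, $0$ or $1$. It confines $y$ to three intervals of
length $O(\eta)$. So $x$ lies in one of a bounded number of cylinders $I_{ww'}$ with
$|w'|=m$. Since $l+m\le n$, their total $\pi_n$-measure is at most
$Ce^{-\gamma m}\mathfrak p[w]$. Summing over $w$ finishes the proof.
\end{proof}

\begin{proof}[Proof of \eqref{eq:compare}]
Here $\rho^2=e^{\Pr(-2J)}$. Recall that $\Pr(0)=\log k$ and $\Pr(-J)=0$. Let $\mu$ be
the equilibrium measure of $-2J$. Then
\[
\Pr(-2J)\le\Pr(-J)-\int J\,d\mu\le-\log E_{\min}.
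\]
Since $\mu$ has full support, the last inequality is strict unless $J$ is constant.

Now let $\mu$ be the equilibrium measure of $-J$. Then
\[
\Pr(0)+\Pr(-2J)\ge2\,\mathrm{Ent}(\mu)-2\int J\,d\mu=0 .
\]
Equality holds if and only if $\mu$ is also the equilibrium measure of $0$ and of
$-2J$. This happens if and only if $J$ is cohomologous to a constant.
\end{proof}

\section{Open partially expanding maps}\label{app:open}

The model of \cite{FW} is the following. One is given finitely many disjoint compact
intervals, indexed by the vertices of a directed graph with primitive adjacency
matrix. We assume that there are at least two of them and, after an affine change of
variable, that they lie in $(0,1)$. To each edge $e$ is attached a smooth map
$\phi_e$, with $0<\phi_e'<1$, from the initial interval of $e$ into the interior of
its final interval. The images $D_e$ of these maps are disjoint. Their inverses
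define an expanding map $\phi^{-1}$ on $\mathcal D:=\bigcup_eD_e$. The trapped set
$K$ consists of the points whose orbit stays in $\mathcal D$.

For real $V,\tau\in C^\infty(\mathcal D)$, the transfer operator is
\begin{equation}\label{eq:open}
\varphi\longmapsto e^{V+\ii\nu\tau}\,\varphi\circ\phi^{-1}.
\end{equation}
In \cite{FW} it is conjugated by a cutoff function which is positive near $K$. Its
resonances are then its nonzero eigenvalues on Sobolev spaces of sufficiently
negative order. Iterating the eigenvalue equation shows that the eigendistributions
are supported in $K$. So the resonances are exactly the nonzero eigenvalues of
\eqref{eq:open} on distributions supported in $K$.

\begin{theo}
\textbf{Open maps.}
Let $\rho=\exp(\frac12\Pr(2(V-J)))$, where $J=\log(\phi^{-1})'$ and the pressure is
that of $\phi^{-1}$ on $K$. For almost every $\tau\in C^\infty(\mathcal D;\R)$ and
every $\beta<1$, the largest modulus of a resonance of \eqref{eq:open} is
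$\rho+O((\log|\nu|)^{-\beta})$ as $|\nu|\to\infty$.
\end{theo}

\begin{proof}
Extend $\phi^{-1}$ to a smooth expanding circle map $E$, with $E(0)=0$, which makes
at least one full turn on each component of $(0,1)\setminus\mathcal D$. The $D_e$
then lie in the interiors of distinct $1$-cylinders. The itineraries of the points of
$K$ form a mixing subshift of finite type. We call its words admissible.

Extend $V$ and $\tau$ smoothly to $S^1$. Choose a smooth function $0\le\chi\le1$
equal to $1$ near $\mathcal D$. We take its support so close to $\mathcal D$ that the
first symbol of any $x\in\operatorname{supp}\chi$ is admissible, and that its first
two symbols form an admissible word whenever also $Ex\in\operatorname{supp}\chi$.
The points whose orbit stays in $\operatorname{supp}\chi$ are then those of $K$.

Define $\hat F_\nu$ by \eqref{eq:F} with $A:=\chi e^V$. An eigendistribution of
$\hat F_\nu$ with nonzero eigenvalue is supported in $K$. On distributions supported
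in $K$, $\hat F_\nu$ coincides with \eqref{eq:open}. So the two operators have the
same resonances.

Sections \ref{sec:upper} and \ref{sec:lower} use only that $A$ is smooth and
nonnegative, and that Lemma \ref{lem:gibbs} holds. It remains to check that lemma.
Let $\mathfrak p$ be the equilibrium measure of $2(V-J)$ on the subshift, with
$\mathfrak p[w]=0$ for non-admissible $w$.
\begin{itemize}
\item The function $G_l$ vanishes on non-admissible cylinders, and
$G_l\le e^{(V-J)_l}$ with equality on $K$. By bounded distortion, the upper bound in
\eqref{eq:gibbs} holds for all $x$. The lower bound holds for $x\in K$.
\item By primitivity there is $n_0$ such that every admissible word has at least two
admissible extensions by $n_0$ symbols. Each of them carries at least a fixed
proportion of its mass. This gives \eqref{eq:decay}.
\item If $n_0$ is large enough, every admissible word of length $n-n_0$ is the
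beginning of the itinerary of a point of $K\cap\Fix(E^n)$. This gives
$Z_n\ge c\rho^n$.
\end{itemize}
The proofs of (a) and (c) in Appendix \ref{app:gibbs} use nothing else. So the
conclusion of Theorem \ref{th:main} holds for $\hat F_\nu$ on a prevalent set
$\mathcal T\subset C^\infty(S^1;\R)$.

Finally, fix a continuous linear extension operator from $C^\infty(\mathcal D)$ to
$C^\infty(S^1)$. The resonances depend only on $\tau|_{\mathcal D}$, and the spectral
radius is upper semicontinuous in $(\nu,\tau)$ and continuous where it exceeds
$\rho/2$. The conclusion can therefore be tested on rational $\nu$, and the set of
$\tau\in C^\infty(\mathcal D;\R)$ satisfying it is Borel. This set contains the
restrictions of all elements of $\mathcal T$. The image under restriction of the
measure of Section \ref{ss:end} gives full mass to each of its translates, so it is
prevalent.
\end{proof}

\end{document}
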